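\documentclass{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbf{R}}
\newcommand{\Hs}{\dot H^{s}}
\newcommand{\pf}{\noindent\emph{Proof:} }
\newcommand{\eop}{\hfill$\Box$\medskip}
\newcommand{\rem}{\medskip\noindent\textbf{Remark:} }
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Polynomial spacetime bounds for the defocusing, intercritical nonlinear Schr\"odinger problem in dimensions $d\geq4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We show that the scattering size of a solution to the defocusing, intercritical nonlinear Schr\"odinger equation is at most a fixed power of its $L_t^\infty\Hs_x$ norm, where $s$ is the critical regularity. This holds without symmetry when $d\geq5$, $0<s<\frac34$, and when $d=4$, $\frac12\leq s<\frac34$. Earlier work in these ranges gave no explicit bound, and for $s<\frac12$ it required radial data.

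\section{Introduction}

The subject of this paper is the defocusing initial value problem
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)=|u|^pu,\qquad u(0)=u_0\in\Hs(\R^d),\qquad s=\frac d2-\frac2p .
\end{equation}
The equation and the $\Hs$ norm are both invariant under
\begin{equation}\label{scaling}
u(t,x)\mapsto\lambda^{2/p}u(\lambda^2t,\lambda x).
\end{equation}
When $s=0$ the critical norm is controlled by the mass $\|u\|_2^2$, and when $s=1$ it is controlled by the energy
\begin{equation}
E(u)=\frac12\|\nabla u\|_2^2+U(u),\qquad U(u)=\frac1{p+2}\int|u|^{p+2}dx .
\end{equation}
We work in the intercritical range $0<s<1$, where neither quantity need be finite. Let $2^*=\frac{2d}{d-2}$ and $2_*=\frac{2d}{d+2}$.

\begin{definition}[Solution]
A solution on $I$ is a function $u\in C(I;\Hs)$ that obeys the Duhamel formula and has $|\nabla|^su\in L_t^2L_x^{2^*}$ on compact subintervals of $I$.
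\end{definition}

\begin{definition}[Scattering size]
Let
\begin{equation}
S_I(u)=\int_I\int_{\R^d}|u(t,x)|^{\frac{(d+2)p}{2}}\,dx\,dt .
\end{equation}
A global solution scatters if $e^{-it\Delta}u(t)$ converges in $\Hs$ as $t\to\pm\infty$.
\end{definition}

\noindent The local theory of \cite{CW1} produces such solutions, and a maximal solution with finite scattering size is global and scatters. See \cite{M1}, \cite{GZ} for homogeneous data. The following was formulated in \cite{KV}.

\begin{conjecture}[Critical norm conjecture]\label{conj}
If $u$ is a maximal solution to $(\ref{nls})$ on $I$ and $\|u\|_{L_t^\infty\Hs_x}\leq A$, then $I=\R$ and $S_\R(u)\leq C(A)$.
\end{conjecture}

\noindent For $d\geq3$ the case $s=0$ is due to \cite{D1}, and the case $s=1$ to \cite{B}, \cite{CKSTT2}, \cite{RV}, \cite{V}. In between, the following is known.

\begin{theorem}\label{known}
Conjecture $\ref{conj}$ holds for $d\geq3$ and $\frac12\leq s<1$. It also holds for $d\geq3$ and $0<s<\frac12$ if $u$ is radial.
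\end{theorem}

\pf For $s=\frac12$ see \cite{KM} and \cite{M2}. For $\frac12<s<1$ see \cite{M1}, \cite{GZ} and \cite{LX}. For the radial result see \cite{M3} and \cite{GMY}. \eop

\noindent All of these proofs rule out a minimal counterexample, so they do not say how $C(A)$ grows. Explicit bounds at critical regularity have mostly come from induction on energy or Bourgain's combinatorial argument. When $s=1$ these give exponential bounds for radial data (\cite{T1}) and larger ones in general (\cite{CKSTT2}, \cite{RV}). See \cite{Bu} for a radial, supercritical result. For the cubic equation, \cite{D3} obtained a polynomial bound in terms of a stronger, Besov norm of the data.

We prove that $C(A)$ is polynomial.

\begin{theorem}\label{main}
Suppose that
\begin{equation}\label{range}
d\geq5,\quad 0<s<\tfrac34,\qquad\text{or}\qquad d=4,\quad \tfrac12\leq s<\tfrac34 .
\end{equation}
There is $C=C(d,p)$ such that, if $u$ solves $(\ref{nls})$ on a compact interval $[t_-,t_+]$ and $\|u\|_{L_t^\infty\Hs_x}\leq A$ with $A\geq2$, then
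\begin{equation}
S_{[t_-,t_+]}(u)\leq A^C .
\end{equation}
\end{theorem}

\begin{corollary}
Conjecture $\ref{conj}$ holds in the range $(\ref{range})$, with no symmetry assumption and with $C(A)=(2+A)^C$.
\end{corollary}

\noindent\textbf{Remark:} Theorem $\ref{main}$ does not cover the whole intercritical range. The condition $s<\frac34$ comes from the error terms in the Morawetz estimate, and the conditions on $d$ come from the double Duhamel estimate. We have not tried to optimize $C$.\medskip

\noindent No compactness is used. Instead we attach a frequency scale to an arbitrary solution. Below, $P_M$ is a Littlewood--Paley projection and $\kappa=A^{-C}$ is a small threshold.

\begin{definition}[Frequency scale]
For dyadic $M$ let $\alpha_M(\phi)=M^{-2/p}\|P_M\phi\|_\infty$. Let $N(t)$ be the largest $M$ with $\alpha_M(u(t))\geq\kappa$, and let $N(t)=0$ if there is none.
\end{definition}

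\noindent Since $u([t_-,t_+])$ is compact in $\Hs$, $N(t)$ is bounded. Also let
\begin{equation}
\ell_\pm(t)=e^{i(t-t_\pm)\Delta}u(t_\pm),\qquad Z=L_t^{2/(1-s)}L_x^{2^*}.
\end{equation}
Theorem $\ref{main}$ follows from two results, in which $u$ satisfies the hypotheses of that theorem.

\begin{theorem}\label{selfsim}
Let $\kappa^{-1}$ be a large power of $A$ and let $L\geq2$. If $I\subset[t_-,t_+]$ is a compact interval on which $N(t)^2\operatorname{dist}(t,\partial I)\leq8L$, then $S_I(u)\leq(AL)^C$.
\end{theorem}

\begin{theorem}\label{bounded}
If $\kappa^{-1}$ and then $L$ are chosen to be large powers of $A$, it is impossible that $[-L,L]\subset[t_-,t_+]$ and
\begin{equation}\label{window}
N(0)=1,\qquad \sup_{|t|\leq L}N(t)\leq2,\qquad \|\ell_\pm\|_{Z([-L,L])}\leq L^{-2}.
\end{equation}
\end{theorem}

\noindent Theorem $\ref{bounded}$ is the main point. It says that a bubble at the locally highest frequency must be visible in one of the free waves $\ell_\pm$. If it is not, then after subtracting a small free wave and truncating in frequency, $u$ has finite, almost conserved energy. The Morawetz estimate supplies a later time at which the potential energy is tiny. The potential energy that was lost is bounded by a double Duhamel integral, and that integral is also tiny.

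The double Duhamel argument goes back to \cite{CKSTT2}. In dimensions $d\geq5$, \cite{T2} used it to localize the nonradiative part of an $H^1$ solution. When $d=4$ the double integral diverges logarithmically. As in \cite{D2}, we deal with this by combining it with an interaction Morawetz estimate.\medskip

\noindent\textbf{Outline of proof:} Section 2 collects linear estimates. Section 3 reduces theorem $\ref{main}$ to theorems $\ref{selfsim}$ and $\ref{bounded}$. Sections 4 and 5 prove the Morawetz and double Duhamel estimates. Theorem $\ref{selfsim}$ is proved in \S6 and theorem $\ref{bounded}$ in \S7.

\section{Harmonic analysis and linear estimates}

Throughout, $a\lesssim b$ means $a\leq A^Cb$. The large exponent $C$ and the small exponent $c>0$ depend only on $d$ and $p$, and may change from line to line. Implicit constants do not depend on any parameter that is still to be chosen. We call $\phi$ \emph{bounded} if $\|\phi\|_{\Hs}\lesssim1$. A \emph{free wave} is a function $e^{it\Delta}\phi$ with $\phi$ bounded.

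Let $P_{\leq N}$ have symbol $\varphi(\xi/N)$, where $\varphi$ is smooth and radial, equals $1$ for $|\xi|\leq1$, and vanishes for $|\xi|\geq2$. Let $P_{>N}=1-P_{\leq N}$ and $P_N=P_{\leq N}-P_{\leq N/2}$. We write $\phi_{\leq N}=P_{\leq N}\phi$, and so on. All frequencies are dyadic. Define $q$, $m$, $\gamma$ by
\begin{equation}
q=\frac{dp}2,\qquad m=\frac q{p+1},\qquad \frac2\gamma=\frac2p-\frac d{p+2}.
\end{equation}
Then $\frac dq=\frac d2-s$ and $\frac dm=\frac d2+2-s$. Moreover $p<2$ and
\[
1<m<2_*<2<q<p+2<2^*<m'.
\]
Besides $Z$, we use the spaces
\begin{equation}
X=L_t^2L_x^{2^*},\qquad X^*=L_t^2L_x^{2_*},\qquad Y=L_t^\gamma L_x^{p+2}.
\end{equation}
The space $Y$ is an interpolation space between $L_t^\infty L_x^q$ and $Z$, and all three are invariant under $(\ref{scaling})$.

\begin{theorem}[Linear estimates]\label{linear}
The following hold with constants depending only on $d$ and $p$.
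\begin{enumerate}
\item $\|e^{it\Delta}\phi\|_{r'}\leq C|t|^{-d(\frac1r-\frac12)}\|\phi\|_r$ for $1\leq r\leq2$.
\item If $ig_t+\Delta g=H$, then $\|g\|_{L_t^\infty L_x^2\cap X}\leq C\|g(t_0)\|_2+C\|H\|_{L_t^1L_x^2+X^*}$. Also $\|e^{it\Delta}\phi\|_Z\leq C\|\phi\|_{\Hs}$.
\item $\|\int_{t_0}^te^{i(t-\tau)\Delta}F(g(\tau))d\tau\|_Y\leq C\|g\|_Y^{p+1}$.
\item $\|e^{it\Delta}\phi\|_{L_x^{2(d+1)/(d-1)}L_t^2}\leq C\|\phi\|_{\dot H^{-1/(d+1)}}$.
\end{enumerate}
\end{theorem}

\pf For the first two see \cite{KT}. The third, from \cite{CW2}, follows from the first and the Hardy--Littlewood--Sobolev inequality in $t$, since $\gamma>p+1$. The fourth follows from Plancherel's theorem in $t$, Minkowski's inequality, and the Stein--Tomas theorem on each sphere; see \cite{RuV}. \eop

\noindent If $\phi$ is bounded, then $\|F(\phi)\|_m\lesssim1$, and Bernstein's inequality gives
\begin{equation}\label{bern}
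\begin{aligned}
\|\phi_{>N}\|_r&\lesssim N^{\frac2p-\frac dr}\quad(2\leq r\leq q),&
\|\nabla\phi_{\leq N}\|_r&\lesssim N^{1+\frac2p-\frac dr}\quad(r\geq2),\\
\|\phi_{\leq N}\|_r&\lesssim N^{\frac2p-\frac dr}\quad(r\geq q),&
\|P_{\leq N}F(\phi)\|_r&\lesssim N^{2+\frac2p-\frac dr}\quad(r\geq m).
\end{aligned}
\end{equation}
By the equation,
\begin{equation}\label{dt}
\|\partial_tu_{\leq N}\|_r\lesssim N^{2+\frac2p-\frac dr}\qquad(r\geq2).
\end{equation}

\begin{lemma}\label{atoms}
If $\phi$ is bounded, then
\begin{equation}\label{refined}
\|\phi_{>N}\|_q\lesssim\sup_{M>N}\alpha_M(\phi)^c .
\end{equation}
If $g$ is $u$ or a free wave, $|J|=M^{-2}$, $t\in J$ and $k\geq1$, then
\begin{equation}\label{persist}
\alpha_M(g(t))^{k+1}\lesssim M^2\int_J\alpha_M(g(\tau))^k\,d\tau .
\end{equation}
\end{lemma}

\pf The first bound is the refined Sobolev inequality $\|f\|_q\leq C\|f\|_{\Hs}^{2/q}\sup_M\alpha_M(f)^{1-2/q}$; see \cite{BCD}. For the second, $\alpha_M(g(t))\lesssim1$, and by $(\ref{dt})$ this function has Lipschitz constant $\lesssim M^2$. \eop

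\begin{lemma}[Mass flux]\label{flux}
If $\phi$ is bounded and $w=\phi_{>\lambda}$, then
\begin{equation}
\|\Im(\bar wP_{>\lambda}F(\phi))\|_1\lesssim\lambda^{2-2s}.
\end{equation}
\end{lemma}

\pf Since $\Im(\bar wF(w))=0$, the integrand is at most a constant times
\[
|w|^{p+1}|\phi_{\leq\lambda}|+|w|\big(|\phi_{\leq\lambda}|^{p+1}+|P_{\leq\lambda}F(\phi)|\big).
\]
Estimate the first product in $L^m\times L^{m'}$ and the second in $L^2\times L^2$, using $(\ref{bern})$. \eop

\noindent We measure regularity by the differences $\delta_h\phi=\phi(\cdot+h)-\phi$. For a frequency $N$ let
\[
W_{lo}=C\big(|u_{\leq N}|^p+|u_{\leq N}(\cdot+h)|^p\big),\qquad
W_{hi}=C\big(|u_{>N}|^p+|u_{>N}(\cdot+h)|^p\big).
\]
Then $|\delta_hF(u)|\leq(W_{lo}+W_{hi})|\delta_hu|$. If $\ell$ is a free wave and $v=u-\ell$, we may therefore write
\begin{equation}\label{split}
\begin{gathered}
(i\partial_t+\Delta)\delta_hv=\delta_hF(u)=H^1+H^2+H^3,\\
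|H^1|\leq W_{lo}|\delta_hv|,\qquad|H^2|\leq W_{hi}|\delta_hv|,\qquad|H^3|\leq(W_{lo}+W_{hi})|\delta_h\ell| .
\end{gathered}
\end{equation}
Note that
\begin{equation}\label{Wbounds}
\|W_{lo}\|_\infty\lesssim N^2,\qquad\|W_{hi}\|_{d/2}\leq C\|u_{>N}\|_q^p,\qquad\|H^3\|_{X^*}\lesssim\|\ell\|_X .
\end{equation}

\section{Reduction to two scenarios}

\begin{lemma}[Local bounds]\label{local}
There is $\eta_0=\eta_0(d,p)>0$ with the following property. If $|J|\leq N^{-2}$ and $\|u_{>N}\|_{L_t^\infty L_x^q(J)}\leq\eta_0$, then $S_J(u)+\|u\|_{Z(J)}\lesssim1$. Moreover, if $\ell$ is a free wave and $v=u-\ell$, then
\begin{equation}\label{localX}
\|\delta_hv\|_{X(J)}\lesssim\|\delta_hv\|_{L_t^\infty L_x^2(J)}+\|\ell\|_{X(J)} .
\end{equation}
\end{lemma}

\pf Apply the Strichartz estimate to $(\ref{split})$, with $H^1\in L_t^1L_x^2$ and $H^2,H^3\in X^*$. The norm $\|\delta_hv\|_{X(J)}$ is finite, so for small $\eta_0$ the contribution of $H^2$ is absorbed. This gives $(\ref{localX})$.

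Now take $\ell=0$, and split $J$ into $\lesssim1$ intervals $J'$ with $|J'|\,\|W_{lo}\|_\infty\ll1$. Then $H^1$ is absorbed as well, so $\|\delta_hu\|_{L_t^\infty L_x^2\cap X(J')}\leq C\|\delta_hu(t')\|_2$ for a fixed $t'\in J'$. Square and integrate against $|h|^{-d-2s}dh$. By Minkowski's inequality, $\|u\|_{L_t^a\dot B^s_{r,2}(J')}\lesssim1$ for every admissible pair $(a,r)$. Sobolev embedding finishes the proof. \eop

\noindent By $(\ref{refined})$, we may and will take $\kappa$ so small that
\begin{equation}\label{kappa}
\|u_{>N}(t)\|_q\leq\eta_0\qquad\text{whenever }N\geq N(t).
\end{equation}

\begin{lemma}[Distant past]\label{far}
If $t_-\leq t_1<t$ and $q\leq r\leq m'$, then
\begin{equation}
\|e^{i(t-t_1)\Delta}u(t_1)-\ell_-(t)\|_r\lesssim(t-t_1)^{-\frac12(\frac2p-\frac dr)} .
\end{equation}
\end{lemma}

\pf The case $r=q$ is Sobolev embedding. The difference equals $-i\int_{t_-}^{t_1}e^{i(t-\tau)\Delta}F(u)d\tau$, so its $L^{m'}$ norm is
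\[
\lesssim\int_{-\infty}^{t_1}(t-\tau)^{s-2}d\tau\lesssim(t-t_1)^{s-1}.
\]
Now interpolate. \eop

\noindent\emph{Proof of theorem $\ref{main}$, assuming theorems $\ref{selfsim}$ and $\ref{bounded}$:} Fix $\kappa$ and $L$ as in those theorems. In the manner of \cite{B} and \cite{T1}, partition $[t_-,t_+]$ into $\lesssim L^C$ intervals $I$ with $\|\ell_\pm\|_{Z(I)}\leq L^{-2}$. By theorem $\ref{selfsim}$ it is enough to show that
\[
\sigma(t)=N(t)^2\operatorname{dist}(t,\partial I)\leq8L\qquad\text{on each }I .
\]
Suppose not. We use a doubling argument, as in \cite{PQS}. Choose $t_0\in I$ with $\sigma(t_0)>\frac12\sup_I\sigma>4L$. If $|t-t_0|\leq\frac12\operatorname{dist}(t_0,\partial I)$, then $N(t)\leq2N(t_0)$. This range of $t$ includes $|t-t_0|\leq LN(t_0)^{-2}$. Translating $t_0$ to $0$ and rescaling $N(t_0)$ to $1$ gives $(\ref{window})$, a contradiction. \eop

\section{Interaction Morawetz estimate}

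We need a frequency localized estimate of the kind proved in \cite{CKSTT2}, \cite{V} and \cite{M1}. Here the low frequencies are not small, and we estimate them by $(\ref{bern})$ alone.

\begin{theorem}\label{morawetz}
Let $z\in C^1(J;\Hs)$ be bounded, with Fourier support in a fixed ball, and suppose $iz_t+\Delta z=F(z)+e$. Let $w=z_{>\lambda}$ and $\mu=\sup_J\|w\|_{\dot H^{1/2}}^2$. Then for $M\geq4\lambda$,
\begin{equation}\label{mor}
\begin{aligned}
M^{3-4s}\int_J\alpha_M(z)^4dt\lesssim{}&\lambda^{-2s}\mu+|J|\big(\lambda^{3-4s}+\lambda^{2-2s}\mu\big)\\
&+\big(\lambda^{-2s}+\lambda^{-1}\mu\big)\|e\|_{X^*(J)}\|\nabla z\|_{X(J)} .
\end{aligned}
\end{equation}
\end{theorem}

\pf Let $\mathcal N=P_{>\lambda}(F(z)+e)$, so that $iw_t+\Delta w=\mathcal N$. Set
\[
\Omega=|w|^2*\frac x{|x|},\qquad\Phi=|w|^2*\frac1{|x|},\qquad\{f,g\}=\Re(f\nabla\bar g-g\nabla\bar f).
\]
Then $\operatorname{div}\Omega=(d-1)\Phi$ and $|\Omega|\lesssim\lambda^{-2s}$. By Hardy's inequality, $\Phi\lesssim\mu$. We quote two standard facts from \cite{CKSTT1} and \cite{V}. First,
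\[
\sup_y\Big|\int\frac{x-y}{|x-y|}\cdot\Im(\bar w\nabla w)\,dx\Big|\leq C\|w\|_{\dot H^{1/2}}^2 .
\]
Second, the action $\mathcal M=2\int\Omega\cdot\Im(\bar w\nabla w)dx$ obeys
\begin{equation}\label{action}
\begin{aligned}
\frac{d\mathcal M}{dt}\geq{}&(d-1)(d-3)\iint\frac{|w(x)|^2|w(y)|^2}{|x-y|^3}dx\,dy\\
&+2\int\Omega\cdot\{\mathcal N,w\}dx-C\mu\|\Im(\bar w\mathcal N)\|_1 .
\end{aligned}
\end{equation}
In particular $|\mathcal M|\lesssim\lambda^{-2s}\mu$. The bracket is antisymmetric, and integration by parts gives
\begin{equation}\label{parts}
\Big|\int\Omega\cdot\{f,g\}\Big|\leq C\int|\Omega||f||\nabla g|+C\int\Phi|f||g| .
\end{equation}
Since $\|w\|_{2^*}\lesssim\lambda^{-1}\|\nabla z\|_{2^*}$, all terms containing $e$ are bounded by the last term of $(\ref{mor})$. By lemma $\ref{flux}$, the rest of the last term of $(\ref{action})$ is $\lesssim\lambda^{2-2s}\mu$.

Now let $b=z_{\leq\lambda}$ and $G=F(z)-F(b)$, so that $|G|\leq C(|w|^{p+1}+|w||b|^p)$. Then
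\[
\{P_{>\lambda}F(z),w\}=-\frac p{p+2}\nabla\big(|z|^{p+2}-|b|^{p+2}\big)-\{G,b\}-\{P_{\leq\lambda}F(z),w\}.
\]
We use
\[
|z|^{p+2}-|b|^{p+2}\geq|w|^{p+2}-C|w|^{p+1}|b|-C|w||b|^{p+1},
\]
together with Young's inequality $|w|^{p+1}|b|\leq\epsilon|w|^{p+2}+C_\epsilon|w||b|^{p+1}$. The positive term $\int\Phi|w|^{p+2}$ absorbs the multiples of $\epsilon$. So by $(\ref{parts})$, $\int\Omega\cdot\{P_{>\lambda}F(z),w\}$ is bounded below by $-C$ times
\[
\|\Omega\|_\infty\int\big(|G||\nabla b|+|w||\nabla P_{\leq\lambda}F(z)|\big)+\int\Phi|w|\big(|b|^{p+1}+|P_{\leq\lambda}F(z)|\big).
\]
By $(\ref{bern})$,
\[
\|w\|_q^{p+1}\|\nabla b\|_{m'}+\|w\|_2\big(\|b\|_\infty^p\|\nabla b\|_2+\|\nabla P_{\leq\lambda}F(z)\|_2\big)\lesssim\lambda^{3-2s}.
\]
This bounds the first term by $\lambda^{3-4s}$. For the second, Hardy's inequality gives $\int\Phi|w||g|\leq C\|w\|_2^3\|\nabla g\|_2$. For $g=|b|^{p+1}$ and $g=P_{\leq\lambda}F(z)$ we have $\|\nabla g\|_2\lesssim\lambda^{3-s}$, so this term is also $\lesssim\lambda^{3-4s}$.

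Finally, let $k_M$ be the kernel of $P_M$. Then $P_Mz=k_M*w$, and
\[
|k_M(x_0-x)||k_M(x_0-y)||x-y|^3\leq CM^{2d-3}.
\]
By the Cauchy--Schwarz inequality, the double integral in $(\ref{action})$ is $\gtrsim M^{3-2d}\|P_Mz\|_\infty^4=M^{3-4s}\alpha_M(z)^4$. Now integrate in time. \eop

\begin{corollary}\label{sparse}
Suppose $\frac12\leq s<\frac34$, $|J|\leq2\rho$ and $N^2\rho\geq1$. Then
\begin{equation}
\int_J\|u_{>N}(t)\|_q^p\,dt\lesssim\rho\,(N^2\rho)^{-c}.
\end{equation}
\end{corollary}

\pf Apply theorem $\ref{morawetz}$ to $z=P_{\leq\Lambda}u$, with $\frac1{64}<\lambda^2\rho\leq\frac1{16}$. Here $\mu\lesssim\lambda^{1-2s}$ and
\[
e=P_{\leq\Lambda}(F(u)-F(z))-P_{>\Lambda}F(z).
\]
The last term is an average of $\delta_hF(z)$ over $|h|\sim\Lambda^{-1}$. Since $|\nabla|^su\in X(J)$, as $\Lambda\to\infty$ we have $\|e\|_{X^*}=O(\Lambda^{-s})$ and $\|\nabla z\|_X=o(\Lambda^{1-s})$. The product tends to zero, so
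\[
\int_J\alpha_M(u)^4dt\lesssim\rho\,(\lambda/M)^{3-4s}\qquad(M\geq4\lambda).
\]
Sum over $M>N$, and use $(\ref{refined})$ and H\"older's inequality. \eop

\section{Double Duhamel estimate}

For an interval $J\subset[t_-,t_+]$ let
\begin{equation}
f(J)=\int_Je^{-it\Delta}F(u(t))\,dt,\qquad f_h(J)=\delta_hf(J).
\end{equation}
Then $-if(J)$ is the increment over $J$ of $e^{-it\Delta}u(t)$. It is also the increment of $e^{-it\Delta}v(t)$, if $v=u-\ell$ with $\ell$ a free wave. In particular $f(J)$ is bounded, and
\begin{equation}\label{incr}
\|f_h(J)\|_2\leq2\|\delta_hv\|_{L_t^\infty L_x^2(J)},\qquad\|f_h(J)\|_2\lesssim|h|^s .
\end{equation}

\begin{definition}
A $K$-multiplier is an operator $\Pi$ of convolution with a measure of total variation at most $C(d)$, whose symbol vanishes for $|\xi|\leq K$.
\end{definition}

\noindent Let $f^j(J)=\int_Je^{-it\Delta}H^jdt$, with $H^j$ as in $(\ref{split})$. The potential $W_{lo}$ varies slowly, so high frequency waves cross it quickly. This gives the following gain.

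\begin{lemma}\label{slow}
If $\Pi$ is a $K$-multiplier, then
\begin{equation}
\|\Pi f^1(J)\|_2\lesssim(1+N^2|J|)^{3/2}(N/K)^{\frac1{d+1}}\|\delta_hv\|_{L_t^\infty L_x^2(J)} .
\end{equation}
\end{lemma}

\pf By $(\ref{bern})$ and $(\ref{dt})$ with $r=\frac{p(d+1)}2$, and the fundamental theorem of calculus,
\[
\Big\|\sup_{t\in J}W_{lo}\Big\|_{L_x^{(d+1)/2}}\lesssim(1+N^2|J|)^pN^{\frac2{d+1}} .
\]
So if $\|\phi\|_2=1$, part 4 of theorem $\ref{linear}$ gives
\[
\int_J\int W_{lo}|e^{it\Delta}\Pi^*\phi|^2\lesssim(1+N^2|J|)^p(N/K)^{\frac2{d+1}} .
\]
Also $\int_J\int W_{lo}|\delta_hv|^2\lesssim N^2|J|\,\|\delta_hv\|_{L_t^\infty L_x^2}^2$. Now use duality, the Cauchy--Schwarz inequality, and $p<2$. \eop

\begin{theorem}[Almost orthogonality]\label{orth}
Let $J,J'\subset[t_-,t_+]$ have length at most $2\rho$ and lie at distance at least $\rho$. Let $\Pi$ be a $K$-multiplier with $K^2\rho\geq1$. Let $\ell$ be a free wave, $v=u-\ell$, and
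\[
\vartheta=\|\ell\|_{X(J\cup J')},\qquad G=\|\delta_hv\|_{L_t^\infty L_x^2(J\cup J')}+\vartheta .
\]
Then
\begin{equation}
|\langle\Pi f_h(J),\Pi f_h(J')\rangle|\lesssim(K^2\rho)^{-c}G^2+\vartheta G .
\end{equation}
\end{theorem}

\pf Choose $N$ so that $\nu=N^2\rho$ lies between $(K^2\rho)^{1/(10d)}$ and four times this number. By lemma $\ref{slow}$, $(\ref{Wbounds})$ and $(\ref{incr})$, on either interval
\[
\|\Pi f^1\|_2\lesssim(K^2\rho)^{-c}G,\qquad\|\Pi f^3\|_2\lesssim\vartheta,\qquad\|\Pi f_h\|_2\lesssim G .
\]
Hence $\|\Pi f^2\|_2\lesssim G$ as well, and it remains to bound the pairing of the two terms $f^2$. For $a\geq2$, the dispersive estimate with $\frac1r=\frac12+\frac1a$ gives
\begin{equation}\label{hihi}
|\langle\Pi f^2(J),\Pi f^2(J')\rangle|\lesssim\rho^{-d/a}G^2\int_J\|W_{hi}\|_a\,dt\int_{J'}\|W_{hi}\|_a\,dt .
\end{equation}
If $d\geq5$, take $a=\max(2,\frac2p)<\frac d2$. Then $2\leq ap\leq q$, so $(\ref{bern})$ gives $\|W_{hi}\|_a\lesssim N^{2-d/a}$. Thus $(\ref{hihi})$ is $\lesssim\nu^{2-d/a}G^2$, and the exponent is negative.

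If $d=4$ we must take $a=2=\frac d2$, and $(\ref{bern})$ gives no decay. Instead, corollary $\ref{sparse}$ shows that $\int_J\|W_{hi}\|_2\,dt\lesssim\rho\nu^{-c}$, and likewise on $J'$. So $(\ref{hihi})$ is $\lesssim\nu^{-c}G^2$. \eop

\section{Self-similar $N(t)$}

\noindent\emph{Proof of theorem $\ref{selfsim}$:} The argument is a version of the non-evacuation argument of \cite{B}. By time translation and reversal it suffices to treat the left half $[0,T]$ of $I$, on which $N(t)^2t\leq8L$. Call $M$ \emph{active} if $\alpha_M(u(t))\geq\kappa$ for some $t\in[0,T]$. For such a $t$ we have $M^2t\leq8L$.

Let $M$ be active, and let $\lambda=M/Q$ with $Q\geq4$. By Bernstein's inequality, $\|u_{>\lambda}(t)\|_2^2\geq c\kappa^2M^{-2s}$. By lemma $\ref{flux}$,
\[
\big|\,\|u_{>\lambda}(t)\|_2^2-\|u_{>\lambda}(0)\|_2^2\big|\lesssim t\lambda^{2-2s}\lesssim LQ^{2s-2}M^{-2s}.
\]
The frequencies $|\xi|>QM$ contribute $\lesssim Q^{-2s}M^{-2s}$ to $\|u_{>\lambda}(0)\|_2^2$. Since $0<s<1$, we can choose $Q\leq(AL)^C$ so that both errors are much smaller than $\kappa^2M^{-2s}$. Then
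\[
\int_{M/Q\leq|\xi|\leq QM}|\xi|^{2s}|\hat u(0,\xi)|^2d\xi\geq c\kappa^2Q^{-2s}.
\]
These shells have overlap $O(\log Q)$. So the active frequencies $M_1>\dots>M_n$ satisfy $n\leq(AL)^C$.

If $t>8LM_j^{-2}$, then $N(t)<M_j$. Since $N(t)$ is active or zero, the points $8LM_j^{-2}$ divide $[0,T]$ into at most $n+1$ intervals. For $j\leq n$, the $j$-th has length at most $8LM_j^{-2}$, and $N(t)\leq M_j$ there. On the last, $N(t)=0$. By $(\ref{kappa})$ and lemma $\ref{local}$, $S_{[0,T]}(u)\lesssim(n+1)L$. \eop

\section{Bounded $N(t)$}

Finally we prove theorem $\ref{bounded}$. Suppose $(\ref{window})$ holds, and write $L=R^{8/(1-s)}$. The parameter $R$ is a large power of $A$ and is chosen last. By H\"older's inequality and interpolation,
\begin{equation}\label{ellpm}
\|\ell_\pm\|_{X([-L,L])}\lesssim L^{-3/2},\qquad\|\ell_\pm\|_{Y([-L,L])}\lesssim L^{-c}.
\end{equation}
For $|t|\leq\frac L2$ let $\ell^t$ be the free wave that equals $u$ at time $t-\sqrt L$. By $(\ref{ellpm})$ and lemma $\ref{far}$ with $r=2^*$,
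\begin{equation}\label{ellt}
\|\ell^t\|_{X([t-2R,t+2R])}\lesssim L^{-3/2}+R^{1/2}L^{-\frac{1-s}4}\lesssim R^{-1}.
\end{equation}
We begin by fixing $\kappa$.

\begin{lemma}\label{decay}
If $\kappa^{-1}$ is a large enough power of $A$, then for $|t|\leq\frac{3L}4$,
\begin{equation}\label{highdecay}
\alpha_M(u(t))\lesssim M^{-c}+L^{-c}\quad(M\geq1),\qquad\|u_{>N}(t)\|_q\lesssim N^{-c}\quad(1\leq N\leq R).
\end{equation}
\end{lemma}

\pf Let $J=[t-\tau',t]$ and $\tilde J=[t-\tau,t]\subset[-L,L]$, with $\tau\geq2\tau'$. Write the Duhamel formula from time $t-\tau$. By lemma $\ref{far}$ with $r=p+2$, $(\ref{ellpm})$, and part 3 of theorem $\ref{linear}$, there are $C_1,c_1>0$ such that
\begin{equation}\label{recur}
\|u\|_{Y(J)}\leq A^{C_1}\Big(L^{-c_1}+(\tau'/\tau)^{1/\gamma}+\|u\|_{Y(\tilde J)}^{p+1}\Big).
\end{equation}
Fix $\epsilon_0=A^{-C}\leq\frac12$ with $3A^{C_1}\epsilon_0^{p/2}\leq1$.

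If $J\subset[-L,L]$ and $|J|\leq\frac14$, then $\|u_{\leq2}\|_{Y(J)}\lesssim|J|^{1/\gamma}$. Also $\|u_{>2}\|_{Y(J)}\lesssim\kappa^c$, by interpolating $(\ref{refined})$ with the $Z$ bound of lemma $\ref{local}$. So we can fix $\kappa$ and $\tau_0\leq\frac14$, both negative powers of $A$, such that $\|u\|_{Y(J)}\leq\epsilon_0$ whenever $|J|\leq\tau_0$.

Now let $\epsilon_{k+1}=\epsilon_k^{1+p/2}$ and $\tau_{k+1}=\tau_k\epsilon_k^{\gamma(p+1)}$. We claim that $\|u\|_{Y(J)}\leq\epsilon_k$ whenever
\[
|J|\leq\tau_k,\qquad J\subset\Big[-L+\sum_{j<k}\tau_j,\,L\Big].
\]
By $(\ref{recur})$, the claim passes from $k$ to $k+1$ as long as $\epsilon_k^{p+1}\geq L^{-c_1}$. Since $\log(1/\epsilon_k)$ grows geometrically, $\tau_k\geq\epsilon_k^C$. Also $\sum\tau_k\leq1$. Therefore $\|u\|_{Y(J)}\lesssim|J|^c+L^{-c}$ for $J\subset[1-L,L]$ with $|J|\leq1$.

Finally, $\alpha_M(u)\lesssim M^{-2/\gamma}\|u\|_{p+2}$. So $(\ref{persist})$ with $k=\gamma$ gives the first bound in $(\ref{highdecay})$, and $(\ref{refined})$ gives the second. \eop

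\noindent Next we sum theorem $\ref{orth}$ over all distances. Let
\[
B_h(\rho)=\sup\{\|f_h(J)\|_2:J\subset[-\rho,\rho]\}.
\]

\begin{lemma}\label{adjacent}
Let $|t|\leq\frac L2$, $|h|\leq1$ and $R^{-1/4}\leq N\leq K\leq R$. Let $\Pi$ be a $K$-multiplier. Suppose that
\[
\eta=\sup_{|\tau-t|\leq N^{-2}}\|u_{>N}(\tau)\|_q\leq\eta_0 .
\]
Then for all $t_-\leq t'\leq t\leq t''\leq t_+$,
\begin{equation}
|\langle\Pi f_h([t',t]),\Pi f_h([t,t''])\rangle|\lesssim\Big(\frac NK+\eta\Big)^cB_h(|t|+2\sqrt L)^2+R^{-c}.
\end{equation}
\end{lemma}

\pf Let $v=u-\ell^t$ and $G=B_h(|t|+2\sqrt L)+R^{-1}$. Then $G\lesssim1$. For $|\tau-t|\leq2R$,
\[
\|\delta_hv(\tau)\|_2=\|f_h([t-\sqrt L,\tau])\|_2\leq G .
\]
Decompose the rectangle $[t',t]\times[t,t'']$ by intersecting it with the square $[t-N^{-2},t]\times[t,t+N^{-2}]$ and with the rectangles
\[
[t-2\rho,t-\rho]\times[t,t+2\rho],\qquad[t-\rho,t]\times[t+\rho,t+2\rho],\qquad\rho=2^jN^{-2},\ j\geq0 .
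\]
Let $J$ be contained in a side of the square. Lemma $\ref{slow}$ bounds $f^1(J)$, and the Strichartz estimate with $(\ref{Wbounds})$, $(\ref{localX})$ and $(\ref{ellt})$ bounds $f^2(J)$ and $f^3(J)$. The result is
\[
\|\Pi f_h(J)\|_2\lesssim\big((N/K)^{\frac1{d+1}}+\eta^p\big)G+R^{-1}.
\]
For $\rho\leq R$, apply theorem $\ref{orth}$ with $\ell=\ell^t$. These rectangles contribute $\lesssim(N/K)^cG^2+R^{-1}\log R$. For $\rho>R$, apply it with $\ell=0$. These contribute $\lesssim(K^2R)^{-c}\lesssim R^{-c/2}$. \eop

\begin{theorem}[Additional regularity]\label{reg}
For $J\subset[-\frac L8,\frac L8]$, $h\in\R^d$ and $1\leq K\leq R$,
\begin{equation}
\|f_h(J)\|_2\lesssim|h|+R^{-c},\qquad\|P_{>K}f_h(J)\|_2\lesssim K^{-c}|h|+R^{-c}.
\end{equation}
\end{theorem}

\pf Since $f(J)$ is bounded, we may assume $|h|\leq1$. Let $J=[t',t]\subset[-\rho,\rho]$ with $\rho\leq\frac L2$. Let $\Pi=P_{>K}$ with $K\geq4$. Then
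\begin{equation}\label{three}
\|\Pi f_h(J)\|_2^2=\big\langle\Pi f_h(J),\,\Pi f_h([t_-,t_+])-\Pi f_h([t_-,t'])-\Pi f_h([t,t_+])\big\rangle .
\end{equation}
We have $e^{i\tau\Delta}f([t_-,t_+])=i(\ell_+-\ell_-)(\tau)$. By $(\ref{localX})$ with $\ell=0$, $\|\delta_hF(u)\|_{X^*(J)}\lesssim L^{1/2}$. So by $(\ref{ellpm})$ the first pairing in $(\ref{three})$ is $\lesssim L^{-1}$.

For the other two pairings, apply lemma $\ref{adjacent}$ at $t'$ and at $t$, with $N\geq2$ and $N$ comparable to $\sqrt K$. Its hypothesis holds by $(\ref{kappa})$, and $\eta\lesssim K^{-c}$ by lemma $\ref{decay}$. Thus
\begin{equation}\label{contract}
\|P_{>K}f_h(J)\|_2\lesssim K^{-c}B_h(\rho+2\sqrt L)+R^{-c}.
\end{equation}
On the other hand, $\|P_{\leq K}f_h(J)\|_2\lesssim K|h|$. Taking $K$ to be a large power of $A$, independent of $R$, we obtain
\[
B_h(\rho)\leq A^C(|h|+R^{-c})+\tfrac12B_h(\rho+2\sqrt L).
\]
Iterate this $\lfloor\sqrt L/8\rfloor$ times, starting at $\rho=\frac L4$, and use $B_h\lesssim1$. This gives $B_h(\frac L4)\lesssim|h|+R^{-c}$, which is the first bound. Inserting it in $(\ref{contract})$ gives the second. \eop

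\noindent Now let $\Lambda\geq2$ be a frequency. Take $R\geq\Lambda^2$ so large that the terms $R^{-c}$ in theorem $\ref{reg}$ are at most $\Lambda^{-2}$. Set
\begin{equation}
\ell=\ell^0,\qquad v=u-\ell,\qquad P=P_{\leq\Lambda},\qquad z=Pv .
\end{equation}
Then $iz_t+\Delta z=F(z)+e$, where
\begin{equation}\label{error}
e=P(F(u)-F(z))-(1-P)F(z).
\end{equation}
Let $h_j=\Lambda^{-1}\mathbf e_j$, where $\mathbf e_j$ is the $j$-th coordinate vector. Then
\begin{equation}\label{grad}
\partial_jP=\Lambda\,\Theta_j\delta_{h_j},
\end{equation}
where $\Theta_j$ has a smooth, compactly supported symbol at scale $\Lambda$. Its kernel is therefore bounded in $L^1$, uniformly in $\Lambda$.

\begin{lemma}[Almost conservation of energy]\label{energy}
If $J\subset[-R,R]$ and $|J|=1$, then
\begin{equation}
\|\nabla z\|_{L_t^\infty L_x^2\cap X(J)}\lesssim1,\qquad\|e\|_{X^*(J)}\lesssim\Lambda^{-1},\qquad\int_J\Big|\frac d{dt}E(z)\Big|dt\lesssim\Lambda^{-c}.
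\end{equation}
\end{lemma}

\pf We have $\delta_hv(t)=-ie^{it\Delta}f_h([-\sqrt L,t])$. So theorem $\ref{reg}$, $(\ref{localX})$ and $(\ref{ellt})$ give
\[
\|\delta_hv\|_{L_t^\infty L_x^2\cap X}\lesssim|h|+\Lambda^{-2},\qquad\|\delta_hv_{>\Lambda/2}\|_{L_t^\infty L_x^2}\lesssim\Lambda^{-c}|h|+\Lambda^{-2}.
\]
With $(\ref{grad})$, this bounds $\nabla z$. Next, $P-1$ is the average of $\delta_h$ against the kernel of $P$, and $1-P=(1-P)P_{>\Lambda/2}$. Therefore
\begin{equation}\label{tail}
\|(1-P)v\|_X\lesssim\Lambda^{-1},\qquad\|(1-P)v\|_{L_t^\infty L_x^2}\lesssim\Lambda^{-1-c}.
\end{equation}
Since $u-z=(1-P)v+\ell$, we get
\[
\|e\|_{X^*}\lesssim\|u-z\|_X+\Lambda^{-1}\|\nabla z\|_X\lesssim\Lambda^{-1}.
\]

By the equation, $|\frac d{dt}E(z)|\leq|\langle F(z),e\rangle|+|\langle\Delta z,e\rangle|$. Since $dp\geq2^*$, the Sobolev and Bernstein inequalities give
\[
\|F(z)\|_{2^*}\lesssim\|z\|_{dp}^p\|\nabla z\|_{2^*}\lesssim\Lambda^{1-p(1-s)}\|\nabla z\|_{2^*}.
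\]
So the first term contributes $\lesssim\Lambda^{-p(1-s)}$.

For the second term, split $u$ and $z$ at a frequency $1\leq N\leq\Lambda$. By lemma $\ref{decay}$ and the bound $\|z_{>N}\|_q\lesssim N^{s-1}$,
\begin{equation}\label{bil}
\int_J\int(|u|^p+|z|^p)|g_1||g_2|\lesssim N^2\|g_1\|_{L_t^\infty L_x^2}\|g_2\|_{L_t^\infty L_x^2}+N^{-c}\|g_1\|_X\|g_2\|_X .
\end{equation}
Insert $(\ref{error})$ into $\langle\Delta z,e\rangle$, and integrate by parts in the term containing $(1-P)F(z)$. The part of $u-z$ that comes from $\ell$ contributes $\lesssim\|P\Delta z\|_X\|\ell\|_X\lesssim\Lambda R^{-1}$. What remains is bounded by $(\ref{bil})$ for the two pairs
\[
(g_1,g_2)=\big((1-P)v,\,P\Delta z\big),\qquad(g_1,g_2)=\big(\nabla P(1-P)v,\,\nabla z\big).
\]
By $(\ref{tail})$, each pair gives $\lesssim N^2\Lambda^{-c}+N^{-c}$. Take $N$ to be a small power of $\Lambda$. \eop

\noindent\emph{Proof of theorem $\ref{bounded}$:} We choose powers of $A$ in the order $N^{-1}$, $\lambda^{-1}$, $T$, $\Lambda$, $R$, each large in terms of the earlier ones.

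First, $\alpha_M(\ell)\lesssim M^{s-1}\|\ell\|_{2^*}$. So $(\ref{persist})$ with $k=2$ and $(\ref{ellt})$ give
\begin{equation}\label{ellatoms}
\alpha_M(\ell(t))\lesssim R^{-1/3}\qquad(|t|\leq R,\ R^{-1/2}\leq M\leq2\Lambda).
\end{equation}
Since $N(0)=1$, it follows that $\alpha_1(z(0))\geq\frac\kappa2$. By Bernstein's inequality,
\begin{equation}\label{lower}
U(z(0))\geq c\,\kappa^{p+2}.
\end{equation}

Next we find a time at which $u$ has dispersed. Apply theorem $\ref{morawetz}$ to $z$ on $[0,T]$, with $\lambda\leq\frac N4$. Since $z$ is bounded in $\Hs$ and in $\dot H^1$, we have $\mu\lesssim1+\lambda^{1-2s}$. Using lemma $\ref{energy}$ and $s<\frac34$,
\[
\frac1T\int_0^T\sum_{M>N}\alpha_M(z)^4dt\lesssim N^{-3}\big(\lambda^c+\lambda^{-2}T^{-1}+\lambda^{-2}\Lambda^{-1}\big).
\]
For suitable $\lambda$, $T$ and $\Lambda$, the right side is at most $N^9$. So there is an interval $J_0=[t_0-N^{-2},t_0+N^{-2}]\subset[0,T]$ with
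\[
\int_{J_0}\sum_{M>N}\alpha_M(z)^4dt\lesssim N^7 .
\]
By $(\ref{ellatoms})$ and $(\ref{persist})$ with $k=4$, we get $\alpha_M(u(t))\lesssim N$ for $t\in J_0$ and $N<M\leq N^{-1}$. For $M>N^{-1}$, lemma $\ref{decay}$ gives $\alpha_M(u(t))\lesssim N^c$. By $(\ref{refined})$ and $(\ref{ellatoms})$,
\begin{equation}\label{quiet}
\sup_{t\in J_0}\big(\|u_{>N}(t)\|_q+\|z_{>N}(t)\|_q\big)\lesssim N^c .
\end{equation}
Interpolate this with $\|z\|_{2^*}\lesssim1$, and use $\|z_{\leq N}\|_{p+2}\lesssim N^{2/\gamma}$. We obtain
\begin{equation}\label{upper}
U(z(t_0))\lesssim N^c .
\end{equation}

It remains to compare $(\ref{lower})$ and $(\ref{upper})$. Let $\zeta(t)=\nabla e^{-it\Delta}z(t)$, so that $E(z)=\frac12\|\zeta\|_2^2+U(z)$. By lemma $\ref{energy}$,
\begin{equation}\label{compare}
\begin{aligned}
U(z(0))-U(z(t_0))&\leq\tfrac12\|\zeta(t_0)\|_2^2-\tfrac12\|\zeta(0)\|_2^2+A^CT\Lambda^{-c}\\
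&\leq|\langle\zeta(t_0),\zeta(t_0)-\zeta(0)\rangle|+A^CT\Lambda^{-c}.
\end{aligned}
\end{equation}
Write one factor as an integral over the past of $t_0$ and the other as an integral over its future:
\[
\zeta(t_0)-\zeta(0)=-i\nabla Pf([0,t_0]),\qquad\zeta(t_0)=i\nabla Pf([t_0,t_+])+\nabla P(\ell_+-\ell)(0).
\]
By $(\ref{bern})$, $(\ref{ellpm})$ and $(\ref{ellt})$, the free waves contribute at most
\[
\|\ell_+-\ell\|_{X([0,T])}\|\Delta P^2F(u)\|_{X^*([0,T])}\lesssim R^{-1}T\Lambda^3 .
\]

In the remaining pairing, insert $1=(1-P_{>K}^2)+P_{>K}^2$, where $K\leq\sqrt N<2K$. The first operator is supported in $|\xi|\leq2K$, and $f(J)$ is bounded for every $J$. So it contributes $\lesssim K^{2-2s}$. By $(\ref{grad})$, the second contributes
\[
\Lambda^2\sum_j\big\langle\Pi_jf_{h_j}([t_0,t_+]),\,\Pi_jf_{h_j}([0,t_0])\big\rangle,\qquad\Pi_j=\Theta_jP_{>K}.
\]
Each $\Pi_j$ is a $K$-multiplier. By $(\ref{quiet})$, lemma $\ref{adjacent}$ applies at $t_0$ with $\eta\lesssim N^c$. By theorem $\ref{reg}$, $B_{h_j}(t_0+2\sqrt L)\lesssim\Lambda^{-1}$. Hence this sum is $\lesssim N^c+\Lambda^2R^{-c}$.

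Combining these bounds with $(\ref{lower})$, $(\ref{upper})$ and $(\ref{compare})$,
\[
\kappa^{p+2}\lesssim N^c+T\Lambda^{-c}+T\Lambda^3R^{-c}.
\]
The implicit constant does not depend on $N$, $T$, $\Lambda$ or $R$. Choosing these in the stated order makes the inequality false. This proves theorem $\ref{bounded}$, and with it theorem $\ref{main}$. \eop

\end{document}
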